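# Quasicrystals at positive temperature, and the complexity of a single free energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ we construct a translation-invariant nearest-neighbour lattice gas on $\mathbb Z^d$ that has aperiodic long-range order at all low temperatures. It has one translation-invariant Gibbs measure, uncountably many extremal Gibbs measures, and no periodic extremal Gibbs measure. These properties survive every small finite-range translation-invariant perturbation. They also occur for the hard-core model on a periodic graph of maximum degree $\Delta$ at any activity above the tree threshold $\lambda_c(\Delta)$. Above that threshold, the free energy of a single fixed periodic graph can be intractable.

## 1. Introduction

A graph $\Gamma$ is *$\mathbb Z^d$-periodic* if $\mathbb Z^d$ acts on it freely with finitely many orbits. Let $f(\Gamma,\lambda)$ be the free energy per vertex of its hard-core model. Extending [We, GK], Briceño [Br] showed that $f(\Gamma,\lambda)$ can be approximated within $\epsilon$ in time $\mathrm{poly}(1/\epsilon)$ if the degrees are at most $\Delta$ and
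$$\lambda<\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta .$$
His hardness result above $\lambda_c$ takes the graph as input and uses disjoint copies of a finite hard instance. It leaves open what can happen on one fixed lattice.

For a fixed Hamiltonian, hardness is known at zero temperature [AI, WC], by running computations on an aperiodic tiling. At positive temperature this approach meets the *quasicrystal problem*: can finite-range interactions maintain aperiodic order in thermal equilibrium? The best previous results that I know are these.

* Miękisz [M1] found a model with Gibbs states of arbitrarily large period as the temperature tends to zero.
* Van Enter, Miękisz and Zahradník [EMZ] obtained non-periodic states in dimension three, with infinite-range interactions.
* Durand, Romashchenko and Shen [DRS] built planar aperiodic tilings that resist independent errors.
* Miękisz and Taati [MT] obtained quasicrystalline states of a finite-range model in dimension four, by stacking a planar tiling along two further directions. Their model also has a "blank" phase, and its other states are not classified. They describe the problem as still widely open.

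### Results

Let $\mathcal O=\varprojlim\mathbb Z^d/2^k\mathbb Z^d$, and let $T_v$ denote translation by $v$. Call a translation-invariant model a *quasicrystal* if:

1. It has exactly one translation-invariant Gibbs measure $\mu$.
2. There is a tail-measurable map $\theta$ into $\mathcal O$ with $\theta(T_vx)=\theta(x)+v$ for $\mu$-almost every $x$.
3. No extremal Gibbs measure is invariant under a finite-index subgroup of $\mathbb Z^d$. Uncountably many are invariant under no nonzero translation.

A *tile set* is a set $\tau\subset C^{2d}$, where $C$ is a finite set of colours and a tile has one colour on each face. For $x\in\tau^{\mathbb Z^d}$, the formal Hamiltonian $\mathcal H(x)$ counts adjacent pairs whose colours do not match. A *tiling* has no mismatches.

**Theorem A.** *For every $d\ge2$ there are a tile set $\tau$, a number $\beta_0$ and numbers $\epsilon_R>0$ with the following property. Let $\beta_0\le\beta<\infty$. Let $\Phi$ depend on the sites within distance $R$ of the origin, with $|\Phi|\le\epsilon_R$. Then the model with weight $\exp(-\beta\mathcal H+\sum_v\Phi\circ T_v)$ is a quasicrystal, and its pressure is analytic in $(\beta,\Phi)$.*

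*Moreover, $\mu$-almost every configuration agrees with an aperiodic tiling outside a set whose density tends to $0$ as $\beta\to\infty$ and $\Phi\to0$.*

In the plane this contrasts with the Ising model [Ai] and with low-temperature Pirogov–Sinai models [DS], which have finitely many extremal states, all periodic.

**Theorem B.** *Let $d\ge2$, $\Delta\ge3$ and $\lambda>\lambda_c(\Delta)$. There is a $\mathbb Z^d$-periodic graph of maximum degree at most $\Delta$ whose hard-core model at activity $\lambda$ is a quasicrystal.*

The threshold is sharp, since the Gibbs measure is unique below it [We]. Taking $\lambda=1$ and $\Delta=6$ gives a $\mathbb Z^2$ shift of finite type with a safe symbol whose unique measure of maximal entropy has an infinite odometer factor.

Let $\mathsf{EEXP}$ and $\mathsf{NEEXP}$ denote deterministic and nondeterministic time $2^{2^{\mathrm{poly}(n)}}$.

**Theorem C.** *Let $d\ge2$ and $\Delta\ge3$, and let $\lambda>\lambda_c(\Delta)$ be rational. Unless $\mathsf{EEXP}=\mathsf{NEEXP}$, there is one $\mathbb Z^d$-periodic graph $\Gamma$ of maximum degree at most $\Delta$ for which no algorithm approximates $f(\Gamma,\lambda)$ within $\epsilon$ in time $\exp((\log(1/\epsilon))^{O(1)})$.*

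The order we obtain is limit-periodic, like that of Robinson tilings. Our tile sets are very large and have positive entropy. We do not address the version of the problem that asks for a uniquely ergodic ground state [M2].

### Method

In a hierarchical tiling, thermal fluctuations give different supertiles different free energies. The difference can grow like the volume and overwhelm the cost of an error.

We remove this effect by *secret-sharing* each supertile among its tiles. A small defect then neither changes the supertile nor learns anything about it. It contributes only a scalar to the partition function, and renormalization becomes a strong contraction.

Self-simulating constructions and the sparse-error argument come from Gács [Gá] and [DRS]. The sharing scheme comes from secure multiparty computation [BGW, CDM]. Property (E2) below is a classical analogue of the Knill–Laflamme condition [KL]. The induction on contour size is in the spirit of Zahradník [Za].

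**Conventions.** Distances are $\ell^\infty$ distances, and an edge is located at its midpoint. A set is *$\rho$-connected* if it is connected by steps of length at most $\rho$. "Connected" alone refers to nearest neighbours. The set $\partial A$ consists of the edges with exactly one endpoint in $A$. The *side* of a finite set is the side of the smallest lattice cube containing it.

## 2. Tile sets that keep secrets

Write $T(A,\xi)$ for the number of tilings of a finite set $A$ with colours $\xi$ on $\partial A$. The *blocks* are $\square_z=Qz+[0,Q)^d$, and $\square_U=\bigcup_{z\in U}\square_z$.

We say that $\tau$ *encodes* $\sigma$ with parameters $(Q,r,t,\kappa)$ if the following four properties hold.

**(E0)** Each tile has an address in $(\mathbb Z/Q)^d$, which can be read from any of its faces. Matching tiles at $v$ and $v+e_l$ have addresses differing by $e_l$.

In a tiling of a connected set, the address at $v$ minus $v$ is therefore constant. We call it the *phase*, and let $T^0$ count tilings of phase $0$.

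**(E1)** In each direction, each colour of $\sigma$ has $M$ *encodings*. These are colourings of a block face, and different colours have disjoint sets of encodings. We have $T^0(\square_z,\xi)=\kappa M^{-d}$ if the faces of $\xi$ encode a tile of $\sigma$, and $T^0(\square_z,\xi)=0$ otherwise.

**(E2)** Let $D$ be finite with $|\partial D|\le t$, and let $\eta$ colour $\partial D$. There is a number $c(D,\eta)$, invariant under $Q\mathbb Z^d$, such that
$$T^0(A\setminus D,\xi\eta)=c(D,\eta)\,T^0(A,\xi)$$
for every finite $A$ containing the $r$-neighbourhood of $D$ and every $\xi$.

**(E3)** A phase-$0$ tiling of a block with at most $t$ sites missing *decodes* to a tile of $\sigma$. For a complete tiling this is the tile in (E1). In a phase-$0$ tiling of two adjacent blocks with at most $t$ sites missing in all, the decoded tiles match.

Summing (E1) over internal faces gives
$$T^0(\square_U,\xi)=\kappa^{|U|}M^{-|\partial U|/2}\,T_\sigma(U,\xi') \tag{1}$$
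when $\xi$ encodes $\xi'$. The count is $0$ when $\xi$ is not an encoding.

**Proposition 1.** *Let $W(n,\omega)$ be a polynomial-time predicate with $m_n\ge1$ solutions $\omega\in\{0,1\}^{3n}$. For every large odd $k$ there are tile sets $\tau_n$ with colours $\{0,1\}^{n^2}$, defined for all large powers of two $n$, such that $\tau_n$ tiles $\mathbb Z^d$ and encodes $\tau_{2n}$ with*
$$Q=n^{k+2},\qquad r=4n^{k+1},\qquad t=\lfloor n/4d\rfloor .$$
*Here $\kappa/m_n$ is an integer, at least $3$, computable in time $\mathrm{poly}(n)$.*

**Proof.** Let $q$ be the least prime above $n$, and put $h=n/4$.

*Step 1: equations.* Consider a Turing machine $\mathsf M$ whose input consists of $n$, a *type* $y\in(\mathbb Z/n)^d$, $2d$ face colours in $\{0,1\}^{4n^2}$, and a string $\omega\in\{0,1\}^{3n}$.

For fixed $n$ and $y$, the Cook–Levin circuit for $n^{(k-1)/2}$ steps of $\mathsf M$ gives a system $\Sigma_y$ of $O(n^{k-1})$ equations $P_e=0$ over $\mathbb F_q$. We use $x^2=x$ for free input bits, $x=1-x'x''$ for gates, and constant values for the fixed inputs and the output. Each equation has degree at most two and at most three variables. Solutions correspond bijectively to accepted choices of the face colours and $\omega$.

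Distribute the variables and equations among $n^k$ *slots*. For $s\le4n^2$, slot $s$ holds the $s$-th bit of each of the $2d$ face colours. Every other slot holds at most one variable or one equation. The circuit is a regular array, so the contents of a given slot can be computed by arithmetic on indices.

*Step 2: sharing.* A *sharing* of a solution consists of symmetric polynomials $F_x(X,Y)$, one for each variable, and $G_e(X,Y)$, one for each equation. Their degrees in each indeterminate are at most $h$ and $2h-1$ respectively. We require that $F_x(0,0)$ is the value of $x$, and that
$$P_e\big((F_x(X,0))_x\big)=X\,G_e(X,0). \tag{2}$$
For any $F_x$ with the right constant terms, the left side vanishes at $0$. So (2) just prescribes $G_e(X,0)$.

A *node* is a pair consisting of a slot and a *party* $i\in\{1,\dots,n\}\subset\mathbb F_q$. A *record* for this node contains:

* for each variable $x$ in the slot, a polynomial $f_{x,i}$ of degree at most $h$;
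* for an equation $e$ in the slot, a polynomial $g_{e,i}$ of degree at most $2h-1$, and a value $a_{e,x,i}$ for each variable $x$ of $P_e$.

We impose the following *tests*, each involving at most two nodes:
$$f_{x,i}(j)=f_{x,j}(i),\qquad g_{e,i}(j)=g_{e,j}(i),$$
$$a_{e,x,i}=f_{x,i}(0),\qquad P_e((a_{e,x,i})_x)=i\,g_{e,i}(0).$$
A sharing passes all tests, with $f_{x,i}=F_x(i,\cdot)$ and $g_{e,i}=G_e(i,\cdot)$. The next two facts hold for any system of quadratic equations.

*Interpolation. If the records of at least $3h$ parties pass all tests among themselves, they come from a unique sharing of a solution.*

Interpolate $F_x$ from $h+1$ of the $f_{x,i}$. The first test makes it symmetric. Every other $f_{x,j}$ agrees with $F_x(j,\cdot)$ at $h+1$ points, and so equals it. The same argument gives $G_e$. Both sides of (2) have degree at most $2h$ and agree at $3h$ points, so (2) holds. Setting $X=0$ shows that the constant terms form a solution.

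*Secrecy. Let $B$ be a set of at most $h$ parties. For any two solutions there is a bijection between their sharings that preserves the "view" $(F_x(j,\cdot),G_e(j,\cdot))_{x,e,\,j\in B}$.*

Put $\pi(X)=\prod_{j\in B}(1-X/j)$. Add to each $F_x$ the multiple of $\pi(X)\pi(Y)$ that produces its new constant term. The prescribed $G_e(X,0)$ changes by a polynomial $\rho$ of degree at most $2h-1$ that vanishes on $B$. Add
$$\rho(X)\pi(Y)+\pi(X)\rho(Y)-\rho(0)\pi(X)\pi(Y)$$
to $G_e$. This restores (2), preserves the view, and is invertible.

*Step 3: tiles.* Number the $\ell=n^{k+1}$ nodes $0,\dots,\ell-1$. Cut $\mathbb Z^d$ into *cells* of side $\ell$. An address modulo $Q=n\ell$ then specifies a cell type $y$ and $d$ nodes $p_1,\dots,p_d$, the coordinates within the cell.

A tile consists of an address and records for $p_1,\dots,p_d$ in the system $\Sigma_y$. Equal nodes must have equal records, and all tests involving only these nodes must hold.

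The colour on an edge in direction $l$ consists of the address of its lower endpoint and the records of the $p_j$ with $j\ne l$. If the edge crosses a cell face, each record is cut down to its polynomial for the variable of that face, if it has one. A colour needs $O(n\log n)\le n^2$ bits, and the colours determine the tile. Property (E0) holds.

In a tiled cell, the record of node $p$ is constant on each hyperplane $\{p_j=p\}$. These hyperplanes meet on the diagonal, and every two nodes meet at some site. Hence phase-$0$ tilings of a cell correspond bijectively to sharings of solutions of $\Sigma_y$.

Call a colouring of a cell face *valid* if it displays the $F_x(i,\cdot)$ for some symmetric polynomials $F_x$ of degree at most $h$ in each indeterminate, one for each variable of that face. Its *secret* is the list of their constant terms. We have shown:

> (∗) A cell has no phase-$0$ tiling unless all its faces are valid. If they are, the number of tilings is the number of solutions of $\Sigma_y$ with these secrets, times an explicit power of $q$ depending only on $y$.

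*Step 4: self-reference.* Call the resulting tile set $\tau_n(\mathsf M)$. Membership in it can be decided from the code of $\mathsf M$ in time polynomial in $n$. The exponent is independent of $\mathsf M$ and $k$, because only $d$ slots are inspected and their indices have $O(\log n)$ bits.

By Kleene's recursion theorem there is a machine $\mathsf M$ that acts as follows.

* If $y=0$, it accepts when the face colours form a tile of $\tau_{2n}(\mathsf M)$ and $W(n,\omega)$ holds.
* If $y\ne0$, it requires $\omega=0$. In each direction $l$, it requires the two colours to be equal if $y$ lies on the $l$-th axis, and both to be zero otherwise.

Its running time is $O(n^{k_0})$, with $k_0$ independent of $k$. For $k\ge2k_0+3$ and large $n$, it finishes within the time allowed in Step 1. Put $\tau_n=\tau_n(\mathsf M)$.

*Step 5: verification.* In a block, cell $0$ holds a tile of $\tau_{2n}$, and the cells on the axes carry its colours across the block. Say that a block face encodes a colour if all its cell faces are valid, the one on the axis has that colour as its secret, and the others have secret zero. Then (∗) gives (E1), with $\kappa/m_n$ an explicit positive power of $q$.

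Every $\tau_n$ is nonempty, because $\Sigma_y$ is solvable for $y\ne0$. Iterating (1) shows that $\tau_n$ tiles arbitrarily large cubes, and hence tiles $\mathbb Z^d$.

Given a finite set $D$, call a party *corrupt* if one of its nodes equals, modulo $\ell$, a coordinate of a site of $D$. Each value of a coordinate on $D$ is also its value on some edge of $\partial D$. So at most $d\min(|D|,|\partial D|)$ parties are corrupt. In the settings of (E2) and (E3), this is at most $h$.

The hyperplanes of the other, *honest*, nodes avoid $D$, so all tests among honest nodes are enforced. By interpolation, the honest records in any union of cells determine a sharing of a solution of the joint system, in which variables on common faces are identified. This proves (E3).

For (E2), let $E$ be the union of the cells meeting the $1$-neighbourhood of $D$. The cells adjacent to $E$ lie in $A\setminus D$. By (∗), the number of tilings of $A\setminus E$ vanishes unless all faces on $\partial E$ are valid, and then it depends on these faces only through their secrets $s$. It therefore suffices to prove
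$$N_D(s)=c(D,\eta)N_\emptyset(s),$$
where $N_D(s)$ counts tilings of $E\setminus D$ with colours $\eta$ on $\partial D$ and valid outer faces with secrets $s$.

First choose the honest records. This amounts to choosing a joint solution with boundary values $s$ and a sharing of it. The colours $\eta$ involve only corrupt records.

Then choose all remaining copies of corrupt records. The tests between honest and corrupt parties, and validity on $\partial E$, refer to the sharing only through the view of the corrupt parties. So the number of choices is a function of that view. By secrecy, its average over sharings is the same for every solution, and so is the number of sharings. This average is $c(D,\eta)$. ∎

## 3. Contour models

A *contour* is a finite nonempty $1$-connected set $\gamma$. Its *hull* is its union with the finite connected components of its complement. A *hole* is a contour equal to its hull. A hole $H$ has side at most $|\partial H|$. If two contours are at distance at least $2$, their hulls are nested or at distance at least $2$.

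We use the boundary theorem of Kesten and Timár [Ti]: *if $H$ is $1$-connected and $H^c$ is connected, then the set of sites at distance exactly $1$ from $H$ is connected.* It follows that $\partial H$ is $3$-connected. This applies to holes, and to the $1$-components of $V^c$ when $V$ is connected.

A *contour weight* assigns a complex number $w(\gamma,\eta)$ to each contour $\gamma$ and each colouring $\eta$ of $\partial\gamma$. We extend it to finite sets by multiplying over $1$-components. For finite $V$, put $V^\circ=\{v:\operatorname{dist}(v,V^c)\ge2\}$ and
$$Z_w(V,\xi)=\sum_{D\subset V^\circ}\sum_\eta w(D,\eta)\,T(V\setminus D,\xi\eta).$$
Write $|w(\gamma)|=\sum_\eta|w(\gamma,\eta)|$ and $|Z_w(V)|=\max_\xi|Z_w(V,\xi)|$, and define
$$\|w\|_{a,\varepsilon}=\sup_v\sum_{\gamma:\,v\in\operatorname{hull}\gamma}\varepsilon^{-|\partial\gamma|}e^{-a|\gamma|}\,|w(\gamma)|.$$

The *filling* of $w$ is the weight supported on holes and given by
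$$u(H,\eta)=\sum_{\gamma:\,\operatorname{hull}\gamma=H}\ \sum_{\eta'}w(\gamma,\eta\eta')\,Z_w(H\setminus\gamma,\eta'). \tag{3}$$
Grouping terms by their outermost contours shows that $Z_u(V,\xi)$ is the part of $Z_w(V,\xi)$ in which all hulls lie in $V$.

Suppose $V$ is connected. By the boundary theorem, removing holes from $V^\circ$, at mutual distance at least $2$, leaves a connected set. So all tilings counted by $Z_u(V,\xi)$ have one phase, determined by $\xi$.

**Lemma 2.** *Let $Z$ satisfy $|Z(U)|\le K^{|\partial U|}e^{a|U|}$ for all $U\subset V$. Let $\|\hat w\|_{a,1/K}\le k$, and let $S$ be finite. Then*
$$\sum_D|\hat w(D)|\,|Z(V\setminus D)|\le K^{|\partial V|}e^{a|V|+k|S|},$$
*where the sum is over those $D\subset V^\circ$ whose contours all have hulls meeting $S$.*

**Proof.** Factor out $K^{|\partial V|}e^{a|V|}$. The rest is at most $\prod_\gamma(1+|\hat w(\gamma)|K^{|\partial\gamma|}e^{-a|\gamma|})\le e^{k|S|}$, the product being over contours whose hulls meet $S$. ∎

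If $Z=Z_w$ and $\hat w$ is supported on contours meeting $S$, the lemma bounds $|Z_{w+\hat w}(V)|$: expand the product of the weights.

## 4. One renormalization step

Let $\tau=\tau_n$ and $\sigma=\tau_{2n}$, with $n$ large. Then
$$4t\le r,\qquad rt\le Q,\qquad |\tau|\le2^Q,\qquad 3\le\kappa\le2^{Q^{d+1}}.$$
The last bound holds because a block has at least $\kappa$ tilings. In this section implied constants depend only on $d$. Put $b=\exp(Q^{d+2})$.

Call a hole *small* if $|\partial H|\le t$, and *large* otherwise. Let $\square_z^+$ be the union of the $5^d$ blocks centred at $\square_z$. The *shadow* of a set is the set of $z$ for which $\square_z^+$ meets it. The shadow of an edge set is that of its endpoints.

For $0\le a\le Q$ and $0<\delta\le1/b$, consider weights supported on holes with
$$|u(H)|\le\delta^{|\partial H|}e^{a|H|}. \tag{4}$$
A *variant of $u$ on a finite set $S$* is such a weight $\tilde u$ that equals $u$ on holes missing $S$ and vanishes on large holes meeting $S$.

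**Lemma 3.** *There is $c_0=c_0(d)>0$ with the following property. Let $u$ be translation invariant and satisfy (4) for small holes. One can define a number $g$ with $|g|\le\delta^{1/4}$, and a translation-invariant contour weight $w'$ for $\sigma$. They depend holomorphically on $u$, and do not depend on $a$ or $\delta$. The number $g$ depends only on the weights of small holes. The weight $w'(\Gamma)$ depends only on those of small holes and of holes with shadow in $\Gamma$.*

*Suppose that (4) holds for all holes. Put $\varepsilon'=\delta^{c_0t}$ and $a'=Q^da-\log\kappa-\operatorname{Re}g$. Then:*

*(i) $\|w'\|_{a',\varepsilon'}\le1$.*

*(ii) Let $\tilde u$ be a variant on $S$, and let $S'$ be the shadow of $S$. There is a weight $\tilde w'$ with $\|\tilde w'\|_{a',\varepsilon'}\le1$, equal to $w'$ on contours missing $S'$, for which the following holds. Let $V$ be finite and connected, let every $1$-component of $V^c$ have more than $t$ boundary edges, and let $\xi$ have phase $0$. Then*
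$$Z_{\tilde u}(V,\xi)=\sum_{V',\xi'}J(V',\xi')\,Z_{\tilde w'}(V',\xi'), \tag{5}$$
*where $\square_z^+\subset V$ for all $z\in V'$, and the coefficients satisfy*
$$\sum_{V',\xi'}(\varepsilon')^{-|\partial V'|}e^{a'|V'|}\,|J(V',\xi')|\le\delta^{-|\partial V|}e^{a|V|+2|S'|}. \tag{6}$$

**Proof.** We work with $\tilde u$. The case $S=\emptyset$ defines $g$ and $w'$.

*Step 1: small clusters become scalars.* In a term of $Z_{\tilde u}(V,\xi)$, split $\partial V\cup\partial D$ into $r$-components. A component with at most $t$ edges misses $\partial V$. It therefore equals $\partial F$ for a union $F$ of small holes. Call such an edge set a *polymer*.

The $r$-neighbourhood of $F$ meets neither $V^c$ nor the other holes. By (E2), we may fill $F$ with tiles at the price of the factor
$$\zeta(\partial F)=\sum_\eta\tilde u(F,\eta)\,c(F,\eta).$$
Applying (E2) to a tileable cube of side $O(Q)$ gives $c(F,\eta)\le e^{O(Q^{d+1})}$. Also $a|F|=O(Q^{d+1})$. Hence $|\zeta(\partial F)|\le\delta^{0.9|\partial F|}$.

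From now on $D$ denotes the union of the remaining holes. Let $\mathcal E(U)$ be the set of edges inside $U$ at distance more than $r$ from $\partial U$. Given $D$, the polymers must lie in $\mathcal E(V\setminus D)$ and be at mutual distance more than $r$. There is no further constraint, because $F$ lies within distance $t\le r/4$ of $\partial F$. Summing over the polymers gives a polymer partition function $\Xi(\mathcal E(V\setminus D))$.

*Step 2: cluster expansion.* There are $r^{O(m)}$ $r$-connected sets of $m$ edges that come within distance $r$ of a given edge. So the sum of $|\zeta(X)|e^{|X|}\delta^{-|X|/2}$ over polymers $X$ within distance $r$ of that edge is at most $1$. This is the Kotecký–Preiss condition [KP]. Their theorem, with clusters grouped by their union, gives for every finite edge set $\mathcal E$
$$\log\Xi(\mathcal E)=\sum_{X\subset\mathcal E}\phi(X),\qquad|\phi(X)|\le\delta^{|X|/2}.$$
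Here $X$ is $r$-connected, and $\phi(X)$ is holomorphic in the weights of the polymers inside $X$.

Call $X$ *short* if $|X|\le t$. For the other sets write $e^{\phi}=1+(e^\phi-1)$, expand, and group the chosen sets by their union $Y$. This gives $\sum_{Y\subset\mathcal E}\psi(Y)$. Every $r$-component of $Y$ has more than $t$ edges, $\psi$ is multiplicative over these components, and
$$|\psi(Y)|\le\delta^{|Y|/4}\prod_{X\subset Y}(1+2\delta^{|X|/4})\le(2\delta^{1/4})^{|Y|}.$$
We obtain
$$Z_{\tilde u}(V,\xi)=\sum_{D,Y,\eta}\tilde u(D,\eta)\,\psi(Y)\,T^0(V\setminus D,\xi\eta)\exp\sum_{\substack{X\subset\mathcal E(V\setminus D)\\X\text{ short}}}\phi(X). \tag{7}$$
In this sum $Y\subset\mathcal E(V\setminus D)$, and every $r$-component of $\partial V\cup\partial D\cup Y$ has more than $t$ edges.

Anchor each short $X$ at the block containing its lexicographically first endpoint. Let $g(z)$ be the sum of $\phi(X)$ over all short $X$ anchored at $z$. Then $|g(z)|\le\delta^{1/4}$. Since $rt\le Q$, the number $g(z)$ depends only on small holes inside $\square_z^+$. It therefore equals a constant $g$ for $z\notin S'$.

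*Step 3: coarse-graining.* Call $z$ *dirty* if it lies in the shadow of $V^c$, $D$ or $Y$, and *clean* otherwise. Every short set anchored at a clean $z$ occurs in (7). By (1), the clean blocks thus contribute a count of $\sigma$-tilings, a factor $\kappa e^{g(z)}$ per block, and a factor $M^{-1/2}$ per boundary face.

Objects whose shadows lie in different $1$-components of the dirty set are more than $4Q$ apart. Anything meeting $\square_z^+$ has $z$ in its shadow. Consequently all the other factors and constraints in (7) split over the $1$-components of the dirty set.

For a component $\Gamma$ that misses the shadow of $V^c$, define
$$\tilde w'(\Gamma,\eta')=\frac{M^{-|\partial\Gamma|/2}}{\prod_{z\in\Gamma}\kappa e^{g(z)}}\sum_{D,Y,\eta,\chi}\tilde u(D,\eta)\,\psi(Y)\,T^0(\square_\Gamma\setminus D,\eta\chi)\exp\sum_X\phi(X). \tag{8}$$
Here $(D,Y)$ satisfies the constraints of (7) with $V=\mathbb Z^d$ and has shadow exactly $\Gamma$. The colouring $\chi$ runs over encodings of $\eta'$. The set $X$ runs over short subsets of $\mathcal E(D^c)$ anchored in $\Gamma$. Formula (8) does not involve $V$, and it has the asserted locality and invariance.

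Let $(V')^c$ be the union of the remaining dirty components. Define $J(V',\xi')$ by the corresponding sum over their contents, with tiled region $V\setminus(\square_{V'}\cup D)$ and prefactor $M^{-|\partial V'|/2}\prod_{z\in V'}\kappa e^{g(z)}$. Then (5) is a regrouping of (7).

*Step 4: estimates.* Consider a term of (8). Put $\Omega=\partial D\cup Y$ and $m=|\Omega|$.

An $r$-connected set of $k>t$ edges can be traversed in $2k$ steps of length at most $r\le Q/t$. So it is covered by $O(k/t)$ balls of radius $Q$. Hence only $O(m/t)$ blocks lie within distance $10Q$ of $\Omega$.

Call $z\in\Gamma$ *deep* if $\square_z^+\subset D$. All other blocks of $\Gamma$ lie within distance $10Q$ of $\Omega$, and no deep $z$ has a neighbour outside $\Gamma$. Therefore $|\partial\Gamma|=O(m/t)$. We choose $c_0$ so that
$$(\varepsilon')^{-|\partial\Gamma|}\le\delta^{-m/10}.$$

In a nonzero term, a deep $\square_z^+$ lies in a large hole that misses $S$, so $g(z)=g$. A deep block contains no tiles and anchors none of the sets $X$ in (8). Each other block costs at most $e^{O(Q^{d+1})}$. Finally, $a|D|\le aQ^d|\Gamma|$. After summing over colours, the contribution of $(D,Y)$ to $|\tilde w'(\Gamma)|$ is thus at most
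$$e^{a'|\Gamma|}\big(e^{O(Q^{d+1})}\delta^{1/4}\big)^m .$$

The set $\Omega$ is $O(Q)$-connected. Indeed, the boundary of each hole is $3$-connected, and disjoint objects with touching shadows have boundaries within distance $O(Q)$. Since $\partial D$ determines $D$, at most $Q^{O(m)}$ pairs $(D,Y)$ have a given point in the hull of their shadow. Hence
$$\|\tilde w'\|_{a',\varepsilon'}\le\sum_{m\ge1}\big(e^{O(Q^{d+1})}\delta^{3/20}\big)^m\le1 .$$

For $J$, let $m=|\partial D|+|Y|$, add $\partial V$ to $\Omega$, and also call $z$ deep when $\square_z^+\subset V^c$. Each $O(Q)$-component of $\Omega$ now meets $\partial V$, so there are $Q^{O(m+|\partial V|)}$ choices of $(D,Y)$. As before, $|\partial V'|=O((m+|\partial V|)/t)$. Moreover
$$e^{a|D|}\,e^{a'|V'|}\prod_{z\in V'}|\kappa e^{g(z)}|\le e^{a|V|+2|S'|}.$$
For small $c_0$, the left side of (6) is therefore at most
$$e^{a|V|+2|S'|}\sum_{m\ge0}\delta^{m/4}\big(e^{O(Q^{d+1})}\delta^{-1/10}\big)^{m+|\partial V|}.$$
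This proves (6). ∎

## 5. Iteration

Let $n_j=2^jn_0$. A subscript $j$ on a parameter refers to the encoding of $\tau_{n_{j+1}}$ by $\tau_{n_j}$. Put
$$L_j=Q_0\cdots Q_{j-1},\quad K_j=b_j^3,\quad\varepsilon_0=K_0^{-2},\quad\delta_j=\varepsilon_j^{1/2},\quad\varepsilon_{j+1}=\delta_j^{c_0t_j}.$$
The ratio $Q_{j+1}/Q_j$ is a constant independent of $n_0$. So we can fix $n_0$ large enough that $b_j^{c_0t_j}\ge K_{j+1}^2$ and $c_0t_j\ge2^{j+1}$ for all $j$. Then
$$\varepsilon_j\le K_j^{-2},\qquad\log(1/\delta_j)\ge2^{j(j-1)/2},\qquad L_j=2^{O(j^2)}. \tag{9}$$

Starting from a weight $w_0$, let $u_j$ be the filling of $w_j$. Let $g_j$ and $w_{j+1}$ be obtained from $u_j$ by Lemma 3.

**Theorem 4.** *Let $w_0$ be translation invariant with $\|w_0\|_{0,\varepsilon_0}\le1$. Then this recursion is defined for all $j$, and $|g_j|\le\delta_j^{1/4}$. The number*
$$f(w_0)=\sum_{j\ge0}L_{j+1}^{-d}(\log\kappa_j+g_j) \tag{10}$$
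*depends holomorphically on $w_0$. For every finite $V$,*
$$|Z_{w_0}(V)|\le K_0^{|\partial V|}e^{|V|\operatorname{Re}f(w_0)}. \tag{11}$$

**Proof.** We show by induction on $m$ that $|u_m(H)|\le\delta_m^{|\partial H|}$ for all small holes at level $m$. Assume this at levels below $m$, so that $g_0,\dots,g_{m-1}$ and $w_0,\dots,w_m$ are defined. Set
$$a_m=0,\qquad a_j=Q_j^{-d}(a_{j+1}+\log\kappa_j+\operatorname{Re}g_j)\quad(j<m).$$
The bounds on $\kappa_j$ give $0\le a_j\le Q_j$.

The *size* of a set at level $j$ is $L_j$ times its side. By a second induction, on $s\le L_mt_m$, we prove the following for all $j\le m$ and all sets of size at most $s$.

* **(A)** The restriction of $w_j$ to such contours has $\|\cdot\|_{a_j,\varepsilon_j}\le1$.
* **(B)** $|u_j(H)|\le\delta_j^{|\partial H|}e^{a_j|H|}$.
* **(C)** $|Z_{w_j}(V)|\le K_j^{|\partial V|}e^{a_j|V|}$.

Assume these for sizes below $s$. For $j<m$, let $u$ be $u_j$ restricted to holes that are small or have size below $s$. It satisfies (4) with $a=a_j$ and $\delta=\delta_j$. A hole with shadow in $\Gamma$ has strictly smaller size than $\Gamma$. So Lemma 3 applied to $u$ yields $g_j$, and a weight equal to $w_{j+1}$ on contours of size at most $s$.

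*Proof of (A).* At level $0$ this follows from the hypothesis. At higher levels it is Lemma 3(i).

*Proof of (B).* In (3), the set $H\setminus\gamma$ has smaller size than $H$. Apply (C) to it, and then apply (A), using $K_j\varepsilon_j\le\delta_j$ and $\partial\gamma=\partial H\sqcup\partial(H\setminus\gamma)$.

*Proof of (C).* We may assume $V\neq\emptyset$. If $j=m$, then $|V|\le t_m^d$, and (A) gives $|Z_{w_m}(V)|\le2^{(Q_m+1)|V|}\le K_m$.

Let $j<m$, and drop the subscript $j$. We first show that
$$|Z_u(V)|\le b^{2|\partial V|}e^{a|V|} \tag{12}$$
for all $V$ of size at most $s$. Both sides factor over connected components, so let $V$ be connected. By translation invariance we may assume that $\xi$ has phase $0$. If the infinite $1$-component of $V^c$ has at most $t$ boundary edges, then $|V|\le t^d$, and the crude count just used proves (12).

Otherwise let $H_1,\dots,H_k$ be the $1$-components of $V^c$ with at most $t$ boundary edges. Put $S=\bigcup H_i$ and $V_1=V\cup S$. Given signs $\omega_i=\pm1$, define a variant of $u$ on $S$ by
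$$\tilde u(H_i,\eta)=\omega_i\,b^{-|\partial H_i|}\,\mathbf 1[\eta=\xi|_{\partial H_i}],$$
with weight zero on all other holes meeting $S$. Averaging over independent uniform signs selects the terms containing every $H_i$:
$$b^{-\sum|\partial H_i|}Z_u(V,\xi)=\mathbb E\big[\omega_1\cdots\omega_k\,Z_{\tilde u}(V_1,\xi|_{\partial V_1})\big].$$

Apply Lemma 3(ii) to $V_1$ with $\delta=1/b$, so that $\varepsilon'\le1/K_{j+1}$. Each resulting $V'$ has size below $s$. By (C) at level $j+1$ and Lemma 2 with $\hat w=\tilde w'-w'$,
$$|Z_{\tilde w'}(V')|\le K_{j+1}^{|\partial V'|}e^{a_{j+1}|V'|+2|S'|}.$$
Now (5) and (6) give
$$|Z_u(V,\xi)|\le b^{|\partial V|}e^{a|V|+a|S|+4|S'|}.$$
Since $|S|\le kt^d$, $|S'|\le6^dk$ and $k\le|\partial V|$, this proves (12).

Holes in $V^\circ$ have size below $s$, so $Z_u=Z_{u_j}$ on subsets of $V$. In $Z_{w_j}(V,\xi)$, fix the union $D$ of the contours whose hulls meet $V^c$. The other contours sum to $Z_u(V\setminus D)$. Each fixed hull contains one of the at most $|\partial V|$ sites of $V^c$ adjacent to $V$. Lemma 2, (A) and (12) then give the bound $(eb^2)^{|\partial V|}e^{a|V|}$, which proves (C).

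Small holes at level $m$ have size at most $L_mt_m$, and $a_m=0$. So (B) completes the induction on $m$. As $m\to\infty$ we have $a_0\to\operatorname{Re}f(w_0)$, and (C) at level $0$ gives (11). Finally, (10) is a uniformly convergent series of holomorphic functions. ∎

## 6. Gibbs measures

Fix $\tau=\tau_{n_0}$ and finite sets $\mathcal A\supset\tau$ and $\mathcal B$. Consider configurations $(x,\omega)\in(\mathcal A\times\mathcal B)^{\mathbb Z^d}$. A site is *correct* if $x$ places tiles on it and its $2d$ neighbours, and its tile matches theirs.

An *$\epsilon$-model* has a translation-invariant formal weight
$$\prod_v e^{-U_v}\,P_v\prod_{R\ge1}e^{\Phi_{R,v}}$$
whose factors satisfy the following conditions.

* $U_v$ depends on $x$ within distance $1$ of $v$. It is zero if $v$ is correct, and lies in $[\log(1/\epsilon),\infty)$ otherwise.
* $P_v>0$ is a probability distribution for $\omega_v$, depending on $x$ within distance $1$ of $v$.
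* $\Phi_{R,v}$ depends on $(x,\omega)$ within distance $R$ of $v$, satisfies $|\Phi_{R,v}|\le\epsilon^{(2R+3)^d}$, and vanishes for large $R$.

**Proposition 5.** *If $\epsilon$ is small enough, depending only on $\tau$ and $\mathcal A$, then every $\epsilon$-model is a quasicrystal. Its pressure is given by (10) for the contour weight constructed below, and is analytic in the interaction. Almost every $x$ agrees with an aperiodic tiling outside a set whose density tends to $0$ with $\epsilon$.*

Theorem A is the case where $\mathcal A=\tau$, $\mathcal B$ is a point, and $U_v$ is $\beta/2$ times the number of mismatches at $v$.

**Proof.** *Step 1: contours.* For complex $|z|\le2$, multiply the factor of each incorrect site by $z$, and replace $e^{\Phi}$ by $1+z(e^\Phi-1)$. Expand the latter factors. Let $D$ be the union of the cubes of radius $1$ about incorrect sites and the cubes of radius $R+1$ about the chosen terms $z(e^{\Phi_{R,v}}-1)$.

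The sites on both sides of $\partial D$ are correct. Summing over $\omega$, and over $x$ inside $D$, therefore gives a product of contour weights $w^z(\gamma,\eta)$.

Put $\epsilon_1=\epsilon^{1/(4\cdot3^d)}$. Each cube $B$ carries a factor of modulus at most $4\epsilon_1^{2|B|}$. Summing over the covers of $\gamma$ by cubes gives
$$|w^z(\gamma)|\le(2|\mathcal A|\epsilon_1)^{|\gamma|}.$$
Hence $\|w^z\|_{0,\varepsilon_0}\le1$ for small $\epsilon$. These bounds remain true if the incorrect sites in a set $S$ receive an additional factor $\epsilon^{-1/2}$.

*Step 2: the pressure.* Let $\Lambda=[0,L_J)^d$, and let $\xi$ be a $J$-fold encoding of one tile of $\tau_{n_J}$. Consider the subharmonic functions
$$h_J(z)=|\Lambda|^{-1}\log|Z_{w^z}(\Lambda,\xi)|-\operatorname{Re}f(w^z).$$
By (11), $h_J\le o(1)$ uniformly on $|z|\le2$ as $J\to\infty$. At $z=0$ all contour weights and all $g_j$ vanish. Applying (1) any fixed number of times, and bounding the remaining tiling count below by $1$, shows that $h_J(0)\to0$.

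For $z\in[1/2,1]$, $Z_{w^z}(\Lambda,\xi)$ is the partition function of a model with bounded finite-range interaction, modified only near $\partial\Lambda$. Its logarithm is $|\Lambda|\,p(z)+O(|\partial\Lambda|)$, where $p(z)$ is the pressure. Here and below, constants may depend on the model.

So $h_J$ converges uniformly on $[1/2,1]$ to the continuous function $p(z)-f(w^z)\le0$. If this function were negative somewhere, then $h_J\le-c<0$ on a fixed interval for all large $J$. That interval has positive harmonic measure from $0$ in the slit disc, which contradicts $h_J(0)\to0$. Hence $p(1)=f(w^1)$.

The bounds of Step 1 allow small complex changes of $U$ and $\Phi$, so the pressure is analytic. They also allow a small multiple of any local function to be added as a new $\Phi_R$. Thus the pressure is differentiable in every local direction. Translation-invariant Gibbs measures are tangent functionals to the pressure [Ge, Chapter 16], so there is exactly one. Call it $\mu$. It is ergodic.

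*Step 3: errors are sparse.* Put $p_0=e^2\epsilon^{1/2}$. We claim that for every finite $S$,
$$\mu(\text{all sites of }S\text{ are incorrect})\le p_0^{|S|}. \tag{13}$$

Give the incorrect sites of $S$ the additional factor $\epsilon^{-1/2}$. By (11) and Lemma 2, the resulting partition function in $\Lambda$ is at most $K_0^{|\partial\Lambda|}e^{f(w^1)|\Lambda|+2|S|}$. By Step 2, the event in (13) has finite-volume probability at most $e^{O(|\partial\Lambda|)}p_0^{|S|}$. Changing the boundary condition costs another factor $e^{O(|\partial\Lambda|)}$. So this bound also holds for $\mu$, uniformly over sets $S\subset\Lambda$ that avoid a boundary layer of fixed width.

Now fix $S$, and take $N\ge c|\Lambda|$ disjoint translates of it in that region. Let $X$ count the translates that are entirely incorrect. For $s>0$, Jensen's inequality and expansion over subfamilies give
$$(1+s)^{\mathbb E_\mu X}\le\mathbb E_\mu(1+s)^X\le e^{O(|\partial\Lambda|)}(1+sp_0^{|S|})^N.$$
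Take logarithms, divide by $N$, let $J\to\infty$, and then let $s\to0$. This proves (13).

*Step 4: decoding.* Put $k=2\cdot4^d$. We may assume that $n_0$ was chosen with $t_0\ge2k^d$. We define partial functions $x^j$, where $x^j(u)$ is the level-$j$ tile *covering* $u+[0,L_j)^d$.

Set $x^0(u)=x_u$ if $u$ is correct. Define $x^{j+1}(u)$ when, for all but at most $k^d$ indices $v\in[-Q_j,2Q_j)^d$, the tile $x^j(u+L_jv)$ is defined and has address $v$. Its value is decoded by (E3) from the non-exceptional indices in $[0,Q_j)^d$. This is legitimate because of the following fact, proved by induction along with the definition.

**(a)** *If $x^j(u)$ and $x^j(u')$ are defined and $|u-u'|<2L_j$, then $u\equiv u'\pmod{L_j}$. Adjacent level-$j$ tiles match.*

This is clear for $j=0$. At level $j+1$, the two regions used in the definition overlap in more than $L_{j+1}^d$ sites. So some site is covered by a non-exceptional level-$j$ tile from each. By induction these two tiles coincide, and comparing addresses gives $u\equiv u'\pmod{L_{j+1}}$. Matching follows from (E3).

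Call $v$ *$j$-good* if a level-$j$ tile covers $L_jv$, and *$j$-bad* otherwise. Put $W_j(v)=Q_jv+(-2Q_j,2Q_j)^d$.

**(b)** *If $W_j(v)$ has at most $k$ points that are $j$-bad, then $v$ is $(j+1)$-good.*

The coordinate hyperplanes in $W_j(v)$ without bad points form a connected set, which misses at most $k^d$ points. By (a), the tiles belonging to this set lie on one grid and match. They therefore have a common phase. The block of that phase containing $L_{j+1}v$ satisfies the definition of $x^{j+1}$. This proves (b).

Each point lies in at most $4^d$ of the sets $W_j(v)$. So if all points of $S$ are $(j+1)$-bad, there are $2|S|$ points that are $j$-bad among at most $(4Q_j)^d|S|$ candidates. Starting from (13), a union bound gives
$$\mu(\text{all points of }S\text{ are }j\text{-bad})\le p_j^{|S|},\qquad p_{j+1}=\big(2(4Q_j)^dp_j\big)^2.$$
Since $\log Q_j=O(j+1)$, we have $p_j\le(Cp_0)^{2^j}$, with $C$ depending only on $\tau$. Thus
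$$\varrho=\sum_j(4Q_j)^dp_j$$
is finite and tends to $0$ with $\epsilon$.

*Step 5: long-range order.* By the Borel–Cantelli lemma, almost surely $W_j(0)$ has no $j$-bad point for all large $j$. Let $u_j$ be the corner of the level-$j$ tile covering the origin. Then $u_{j+1}\equiv u_j\pmod{L_j}$ for large $j$, so $\theta=\lim u_j$ exists in $\mathcal O$.

By (a), the level-$j$ tiles covering two fixed sites have congruent corners for large $j$. Hence $\theta\circ T_v=\theta+v$, and $\theta$ has the Haar distribution. Each event $\{\theta\equiv u\bmod L_j\}$ is invariant under $L_j\mathbb Z^d$, and so agrees almost surely with a tail event [Ge, Proposition 14.9]. We may thus take $\theta$ to be tail measurable.

In almost every extremal component of $\mu$, the value of $\theta$ is constant, and a translation by $v$ changes it by $v$. This gives uncountably many extremal Gibbs measures with no period.

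Suppose an extremal Gibbs measure $\nu$ were invariant under a finite-index subgroup. The average of its translates would equal $\mu$, so $\nu\ll\mu$. Under $\nu$, the map $\theta$ would then be both constant and equivariant, which is impossible. So the model is a quasicrystal.

*Step 6: a nearby tiling.* Call the origin *regular* if no $W_j(0)$ contains a $j$-bad point, and define regularity at other sites by translation. Regular sites have density at least $1-\varrho$.

For large $J$, start with the tile $x^J(u_J)$ and descend through the levels. At each level, keep the blocks in which all tiles of $x^j$ are present and encode the prescribed tile of the level above. Adjacent kept blocks match by (a). Choose encodings on the remaining faces, and fill the remaining blocks by (E1).

This gives a tiling of $u_J+[0,L_J)^d$ that agrees with $x$ at every regular site. These cubes almost surely exhaust $\mathbb Z^d$, since $\theta$ is Haar distributed. Compactness gives a tiling of $\mathbb Z^d$. Finally, $\theta$ is defined and equivariant on every tiling, so no tiling has a nonzero period. ∎

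## 7. The hard-core model

We use the gadgets of Sly and Sun [SS, Section 4], in the form described in [C+, Section 3].

> For $\Delta\ge3$ and $\lambda>\lambda_c(\Delta)$ there are $0<q_0<q_1<1$ with the following property. For every $N$ and $\eta>0$ there is a finite graph of maximum degree at most $\Delta$, with disjoint sets $T^+,T^-$ of $N$ *terminals* each, of degree at most $\Delta-1$. Each independent set has a label $s\in\{0,1\}$. Under the hard-core measure, label $s$ and any given terminal pattern occur together with probability within a factor $e^{\pm\eta}$ of $\frac12\mathsf Q^s(\text{pattern})$. Here $\mathsf Q^s$ is the product measure with occupation probabilities $q_s$ on $T^+$ and $q_{1-s}$ on $T^-$.

**Proof of Theorem B.** Take one gadget for each site of $\mathbb Z^d$ and each tile of $\tau$. Two gadgets *conflict* if they are at the same site, or if they are at adjacent sites and their tiles do not match.

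Join each conflicting pair by $2k$ edges between $T^+$ terminals. Attach pendant vertices to some $T^-$ terminals. Do this periodically, using each terminal at most once, so that degrees stay at most $\Delta$.

Under the product measures, a joining edge contributes the factor
$$1-q_sq_{s'}=\text{const}\cdot e^{-\alpha(s+s')-Jss'}.$$
Here $\alpha>0$. Also $J>0$, because $(1-q_0q_1)^2-(1-q_0^2)(1-q_1^2)=(q_1-q_0)^2$. A pendant vertex contributes $1+\lambda(1-q_{1-s})=\text{const}\cdot e^{hs}$, with $h>0$.

By simultaneous Diophantine approximation, there are arbitrarily large multiples $k$ of $2d+1$ for which $kJ$ and $k\alpha$ are arbitrarily close to $h\mathbb Z$. For a gadget with $D$ conflicts, let the number of pendant vertices be the integer nearest to $k(J+2\alpha D)/h$. Up to a constant and arbitrarily small fields, the labels then have energy
$$kJ\Big[\sum_v(N_v-1)^2+2\sum ss'\Big].$$
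Here $N_v$ counts the gadgets at $v$ with label $1$, and the second sum is over conflicts between adjacent sites.

Let $x_v\in\mathcal A=2^\tau$ be the set of tiles with label $1$ at $v$, and identify $\tau$ with the singletons. Spread each term $(N_v-1)^2$ evenly over $v$ and its neighbours, and each conflict term evenly over its two sites. This defines $U_v$, which is zero at correct sites and at least $kJ/(2d+1)$ at the others.

Assign each new edge to the site of its gadgets, choosing the lower site if there are two. Let $\omega_v$ list the states of the edges assigned to $v$, an edge having three allowed states. Let $P_v$ be their conditional law under the product measures, given the labels. Put the residual fields and the logarithms of the gadgets' error factors into $\Phi_{1,v}$.

Choose first $k$, then $N$, and then a small $\eta$. We obtain an $\epsilon$-model with $\epsilon$ as small as we wish, while $\mathcal A$ stays fixed.

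Given $(x,\omega)$, the remaining states of the gadgets are independent, with fixed laws. The map to $(x,\omega)$ therefore induces an affine, translation-equivariant bijection between the Gibbs measures of the two models. Proposition 5 completes the proof. ∎

If $\lambda$ is rational, we may afterwards replace $q_0,q_1$ by nearby rationals and absorb the change into $\Phi_1$. All factors of the $\epsilon$-model are then rational, and
$$|\Gamma/\mathbb Z^d|\,f(\Gamma,\lambda)=\log c_\Gamma+f(w^1) \tag{14}$$
for a rational constant $c_\Gamma>0$.

## 8. Proof of Theorem C

By padding, there is an $\mathsf{NEEXP}$-complete language decidable in nondeterministic time $2^{2^{|x|}}$. Associate to $x$ the number $n=2^k$, where $k$ has binary expansion $1x$. There is then a polynomial-time predicate on $\{0,1\}^n$ whose number of solutions $s_n$ is positive exactly when $x$ is in the language. It suffices to decide whether $s_{n_J}>0$ in time $2^{\mathrm{poly}(J)}$.

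For $i=1,2$, apply Proposition 1 with a predicate having
$$m_n^{(i)}=1+i\,2^ns_n$$
solutions. Use the same exponent and the same $n_0$ in both cases. Section 7 gives two fixed graphs $\Gamma_1$ and $\Gamma_2$. Suppose that both free energies can be computed within $2^{-N}$ in time $2^{\mathrm{poly}(N)}$.

We first show that, for each model, $\sum_jL_{j+1}^{-d}g_j$ can also be computed to this precision in this time. By (9), every $g_j$ with $|g_j|>2^{-N}$ has $j^2=O(\log N)$, and hence $L_{j+1}=\mathrm{poly}(N)$. We may ignore all other $j$.

In the family $w^z$ of Section 6, $g_j(z)$ is holomorphic and bounded by $1$ on $|z|<2$. So its Taylor polynomial of degree $N$ gives $g_j(1)$ within $2^{-N}$. We compute this polynomial exactly, by running the recursion in $\mathbb Q[z]/(z^{N+1})$. The formulas for $u$, $\zeta$, $\psi$, $g$ and $w'$ are finite sums, the numbers $c(F,\eta)$ are ratios of tiling counts, and
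$$\phi(X)=\sum_{X'\subset X}(-1)^{|X\setminus X'|}\log\Xi(X').$$
Logarithms are applied to series with constant term $1$, and exponentials to series with constant term $0$.

All sets involved have size $O(L_{j+1})$, in the sense of Section 5. There are therefore $O(j+1)$ rounds, each with $2^{\mathrm{poly}(N)}$ terms. Each round multiplies bit lengths by at most $2^{\mathrm{poly}(N)}$. The total time is $2^{\mathrm{poly}(N)}$.

The factors $\kappa_j/m_{n_j}$ are computable by Proposition 1. So (10) and (14) allow us to compute
$$\Theta=\sum_jL_{j+1}^{-d}\log\frac{1+2^{n_j+1}s_{n_j}}{1+2^{n_j}s_{n_j}}$$
within $\eta=L_{J+1}^{-d}/100=2^{-O(J^2)}$, in time $2^{\mathrm{poly}(J)}$.

The logarithm is $0$ if $s_{n_j}=0$. Otherwise it is within $2^{-n_j}$ of $\log2$. Compute the terms with $2^{n_j}\le1/\eta$ by exhaustive search and subtract them. What remains is within $\eta$ of
$$(\log2)\sum_jL_{j+1}^{-d}\,\mathbf 1[s_{n_j}>0],$$
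summed over the remaining $j$. Successive coefficients decrease by a factor of more than $100$. We can therefore read off the indicators for $j\le J$ one at a time.

This gives $\mathsf{NEEXP}=\mathsf{EEXP}$. If these classes differ, then one of $\Gamma_1,\Gamma_2$ is the required graph. ∎
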